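\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\oE}{\overline{E}}
\newcommand{\ob}{\overline{b}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Self-similar measures with dense rotations]{On the absolute continuity of self-similar measures with arbitrary dense rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

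\begin{abstract}
Let $d\ge3$, and let $U_1,\dots,U_\ell$ generate a dense subgroup of $SO(d)$. We prove that every non-atomic self-similar measure with these rotations and given weights is absolutely continuous, provided its contraction ratios are close enough to $1$. No spectral gap, separation or arithmetic condition is assumed. The threshold is locally uniform, so absolute continuity holds on a nonempty open subset of the full parameter space.
\end{abstract}

\maketitle

\section{Introduction and the main result}

\subsection{Introduction}

Let $\Phi=\{\varphi_i(x)=r_iU_ix+a_i\}_{i=1}^{\ell}$ be an iterated function system (IFS) on $\R^d$, where $0<r_i<1$, $U_i\in SO(d)$ and $a_i\in\R^d$. Let $p=(p_i)_{i=1}^\ell$ be a probability vector with positive entries. The self-similar measure of $\Phi$ and $p$ is the only Borel probability measure with
\[
\mu=\sum_{i=1}^{\ell}p_i\cdot\varphi_i\mu
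\]
(see \cite{Hut}). It is a point mass if the maps have a common fixed point, and has no atoms otherwise. A central problem about these measures is to decide which of them are absolutely continuous.

A necessary condition is the Rajchman property, that is, decay of the Fourier transform $\widehat\mu(\xi)=\int e^{i\jp{\xi,x}}\,d\mu(x)$ at infinity. On the line, the obstructions to it were found by Erd\H{o}s \cite{Er}, Salem \cite{Sa}, Li and Sahlsten \cite{LS} and Br\'emont \cite{Br}. Rapaport \cite{Ra} described them in every dimension. By his theorem, an affinely irreducible system can generate a non-Rajchman measure only if its linear parts act on some nonzero subspace through a finite-by-cyclic group. This never happens when $d\ge3$ and the rotations generate a dense subgroup of $SO(d)$. One may therefore hope that such systems, once they overlap sufficiently, are absolutely continuous without any exceptional parameters.

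The model for this question is the Bernoulli convolution, which comes from the IFS $\{x\mapsto\lambda x\pm1\}$ with equal weights. It is absolutely continuous for almost every $\lambda\in(1/2,1)$ by Solomyak \cite{So}, and outside a set of dimension zero by Shmerkin \cite{Sh}. Explicit algebraic parameters are treated in \cite{Va3}, \cite{Ki} and the recent preprint \cite{Alg}, and singular examples beyond those of Erd\H{o}s appear in \cite{OA2}. It is an old open problem whether absolute continuity holds for \emph{all} $\lambda$ close to $1$. In higher dimensions the following conditional answer is known.

\begin{thm}[Lindenstrauss--Varj\'u, \cite{LV}]\label{thm:LV}
Let $d\ge3$, and suppose that some power of the operator $\Psi\mapsto\sum_ip_i\Psi(U_i^{-1}\,\cdot\,)$ has norm less than $1$ on the mean zero functions in $L^2(SO(d))$. For every $n$ there is $r_*<1$, depending on $d$, $n$, $p$ and this spectral gap, such that $\mu$ has an $n$ times differentiable density whenever all $r_i>r_*$ and the maps have no common fixed point.
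\end{thm}

The spectral gap is known for rotations which generate a dense subgroup and have algebraic entries \cite{BG,BdS}. Whether density alone implies it is a well-known problem, open even for almost every pair of rotations (see \cite{PS}). Kittle and Kogler \cite{KK1,KK2} obtained absolute continuity by a different method. Their criterion involves the rate at which compositions of the maps separate, and they verify it for systems with algebraic coefficients. Thus both approaches rest on arithmetic information about the rotations. Such information has recently been dispensed with in two related problems, namely the dimension of self-similar measures on the line \cite{OA1}, and the absolute continuity of projections of self-similar measures with dense rotations \cite{JS}.

Here we show that density of the rotations is enough for the absolute continuity of $\mu$ itself.

\subsection{The main result}

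Throughout, $K$ is a closed connected semisimple subgroup of $SO(d)$ which acts irreducibly on $\R^d$, where $d\ge3$. The main case is $K=SO(d)$.

\begin{defn}
A tuple $(U_i)_{i=1}^\ell\in K^\ell$ is called dense if it generates a dense subgroup of $K$.
\end{defn}

For $\ell\ge2$ the dense tuples form an open subset of $K^\ell$ of full measure.

\begin{thm}\label{thm:main}
Let $\cU\subset K^\ell$ be a compact set of dense tuples, let $p_*>0$, and let $2\le q,Q<\infty$. Then there exists $r_*<1$ with the following property. Suppose that
\begin{enumerate}
\item $(U_i)_{i=1}^\ell\in\cU$;
\item $r_*<r_i<1$ and $p_i\ge p_*$ for $1\le i\le\ell$;
\item the maps $\varphi_i(x)=r_iU_ix+a_i$ have no common fixed point.
\end{enumerate}
Then the self-similar measure $\mu$ is absolutely continuous, its density lies in $L^q(\R^d)$, and
\[
\int|\widehat\mu(\xi)|^2\log^Q(2+|\xi|)\,d\xi<\infty .
\]
\end{thm}

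A few comments are in order.
\begin{itemize}
\item Taking $\cU$ to be a single tuple removes the spectral gap hypothesis from the absolute continuity statement of Theorem \ref{thm:LV}. Our regularity is weaker than in that theorem. We do not obtain a continuous density, or power decay of $\widehat\mu$.
\item Nothing is assumed about relations between the maps. There may be exact overlaps or super-exponentially close cylinders. At the other extreme the rotations may generate a free group, in which case conditioning on the linear parts gives $\mu$ no convolution structure.
\item Some lower bound on the ratios is needed, since $\mu$ is singular when $\sum p_i\log p_i^{-1}<d\sum p_i\log r_i^{-1}$. Our argument does not identify the optimal threshold.
\end{itemize}

As far as we know, the following gives the first open set of parameters, in any dimension, on which all self-similar measures are absolutely continuous.

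\begin{cor}
Let $d\ge3$ and $\ell\ge2$. In the space of all parameters $(r_i,U_i,a_i,p_i)_{i=1}^\ell$, those for which $\mu$ has an $L^2$ density form a set with nonempty interior.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to a compact neighbourhood $\cU$ of a dense tuple in $SO(d)^\ell$, with $p_*=1/(2\ell)$. Having no common fixed point is an open condition.
\end{proof}

\subsection{Examples}

\begin{example}
Let $U_1,U_2\in SO(3)$ be rotations about perpendicular axes, by angles $\vartheta_1\notin\pi\mathbb{Q}$ and $\vartheta_2\notin\pi\mathbb{Z}$. This pair is dense. Hence the IFS $\{x\mapsto r_1U_1x,\ x\mapsto r_2U_2x+a\}$ with equal weights generates an absolutely continuous measure for all $a\ne0$ and all $r_1,r_2$ close to $1$. One may take $\vartheta_1=\vartheta_2=1$, or angles with arbitrarily good rational approximations.
\end{example}

\begin{example}
Let $K$ be the group of unit quaternions, acting on the quaternions $\R^4$ by left multiplication. The theorem then applies to the systems $\{x\mapsto\lambda_1x-1,\ x\mapsto\lambda_2x+1\}$ for which $\lambda_1/|\lambda_1|$ and $\lambda_2/|\lambda_2|$ form a dense pair. These are noncommutative analogues of Bernoulli convolutions.
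\end{example}

\subsection{About the proof}

Put $\eta=\max_i\log r_i^{-1}$, which is small. Let $\mu_u$ be a smoothing of $\mu$ at scale $2^{-u}$, and let $f_u=\partial_u\mu_u$. We show by induction that $f_u$ has size at most $u^{-Q}$. A Fourier argument gives this on a long initial range of scales. Suppose that it holds up to a large scale $M$.

The induction hypothesis provides a smooth and almost stationary density $\rho$. By convexity, the energy $\int|f_u|^q\rho^{1-q}$ is then essentially nonincreasing in $u$. We must show that it is halved at least $C\log M$ times before the scale $M/2$, for a large constant $C$. If not, we split the scales into about $\log M$ stages, on each of which the energy drops by a bounded factor.

The loss in the convexity inequality measures how far $f_u$ is from being invariant under the isometries $\varphi_w^{-1}\varphi_{w'}$ which are close to the identity. It follows that for typical words $w,w'$ with contraction ratio about $2^{-\sigma}$, this isometry is an approximate symmetry of $f_u$ at all but $O(\sigma)$ scales of a stage. On the other hand, an isometry of size somewhat larger than $2^{-u}$ is never an approximate symmetry of $f_u$.

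Now let $Z$ be a small approximate symmetry. We can conjugate it by $2^{c\sigma/\eta}$ of the above isometries. Within a stage, the conjugates can branch from a given one at only $O(\sigma)$ scales, which is too few to tell them all apart. Hence two of them agree up to the end of the stage, and the corresponding commutator is a much smaller approximate symmetry. We repeat this through all the stages, multiplying $\sigma$ by a constant each time. The result is an isometry of size at most $2^{-M/2}$ which is built from words whose length is a small power of $M$. Its rotation part is too large for that, because of a weak Diophantine property that every dense tuple enjoys.

This Diophantine property is due to Breuillard \cite{Bre1}, and we repeat his derivation in order to make it locally uniform. The idea of converting near coincidences between words into smoothness, one scale at a time, comes from \cite{Va3,BV,Ki,KK1}. The function $f_u$ is a version of Kittle's detail. Combining the pigeonhole principle with iterated commutators is in the spirit of the Solovay--Kitaev theorem and of Thom \cite{Th}. The Fourier argument for the first scales adapts the low frequency estimates of \cite{Va2,LV}.

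\subsection*{Organisation of the paper}

Section \ref{sec:prelim} fixes the notation. Section \ref{sec:rot} collects what we need about the rotations, and Section \ref{sec:first} treats the first scales. The energy is studied in Section \ref{sec:energy}, and the approximate symmetries in Section \ref{sec:sym}. The induction is completed in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notations}

Logarithms are to base $2$. We write $B(x,r)$ for closed balls, $\jp{x}=(1+|x|^2)^{1/2}$, and $dV$ for the Haar probability measure of $K$. Distances in $K$ are measured in the operator norm.

The data $K,\ell,\cU,p_*,q,Q$ are fixed. By compactness we may assume that $\cU$ is a small neighbourhood of one dense tuple, and we may shrink it finitely many times. \emph{The letters $c,C$ denote positive constants which depend only on these data.} Set
\[
\eta:=\max_i\log r_i^{-1}.
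\]
We always assume that $\eta$ is small in terms of the fixed data. It is essential that $c$ and $C$ do not depend on $\eta$.

Let $\Lambda=\{1,\dots,\ell\}$. For a word $w=i_1\dots i_n$ put $|w|=n$ and $\varphi_w=\varphi_{i_1}\circ\dots\circ\varphi_{i_n}$. Define $r_w,U_w,p_w$ as the corresponding products, and let $s_w=\log r_w^{-1}$. A cut-set is a finite set of words containing exactly one prefix of each infinite sequence. For any cut-set $\cC$ we have $\mu=\sum_{w\in\cC}p_w\cdot\varphi_w\mu$. Given $\sigma\ge0$, let $\cW_\sigma$ be the cut-set of the words which are minimal subject to $s_w\ge\sigma$. Then $\sigma\le s_w\le\sigma+\eta$ for $w\in\cW_\sigma$. Similarities act on functions as on densities, so that $\varphi_wF=r_w^{-d}F\circ\varphi_w^{-1}$.

By an isometry we mean a map $Z(x)=U_Zx+Z(0)$ with $U_Z\in K$. Its size is
\[
\tau(Z):=\|U_Z-I\|+|Z(0)|,
\]
and for a word $w$ we write $Z^w:=\varphi_w^{-1}Z\varphi_w$. For isometries $Z,Z'$ we have $|Z(x)-x|\le\tau(Z)\jp{x}$,
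\begin{equation}\label{eq:tau}
\tau(Z^{-1}Z')=\|U_Z-U_{Z'}\|+|Z(0)-Z'(0)|,
\end{equation}
and $\tau(Z^{-1}Z'Z)\le(1+\tau(Z))\tau(Z')$.

\subsection{Normalisation}

The function $x\mapsto\max_i|\varphi_i(x)-x|$ attains its minimum, which is positive. After conjugating $\Phi$ by a translation and a homothety, we may assume that
\begin{equation}\label{eq:norm}
\max_i|a_i|=\eta\quad\text{and}\quad\max_i|\varphi_i(x)-x|\ge\eta\ \text{ for all }x\in\R^d.
\end{equation}
In particular $|\varphi_w(0)|\le\eta|w|$, and so
\begin{equation}\label{eq:conj}
\tau(Z^w)\le2^{s_w}(1+|w|)\tau(Z).
\end{equation}
For $k\ge1$ we have $\sum_ip_ir_i^k\le1-c\eta$. The measure $\mu$ is the law of $\sum_{n\ge0}r_{i_1\dots i_n}U_{i_1\dots i_n}a_{i_{n+1}}$, where the letters are independent with law $p$. Hence Minkowski's inequality gives
\begin{equation}\label{eq:moments}
\Big(\int|x|^k\,d\mu\Big)^{1/k}\le\eta\sum_{n\ge0}(1-c\eta)^{n/k}\le Ck .
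\end{equation}

\subsection{Orbits of $K$}

By irreducibility and Schur's lemma,
\begin{equation}\label{eq:schur}
\int\jp{V\xi,y}\,dV=0\quad\text{and}\quad\int\jp{V\xi,y}^2\,dV=|\xi|^2|y|^2/d\qquad(\xi,y\in\R^d).
\end{equation}

\begin{lem}\label{lem:osc}
The integral $\int e^{i\jp{V\xi,y}}\,dV$ tends to $0$ as $|\xi||y|\to\infty$.
\end{lem}

\begin{proof}
For unit vectors $\xi,y$ the function $V\mapsto\jp{V\xi,y}$ is real analytic, and it is nonconstant by \eqref{eq:schur}. So its critical set is closed and null. Cut off a neighbourhood of this set with small measure, and integrate by parts on the rest. This bounds $\int e^{iR\jp{V\xi,y}}\,dV$ for large $R$, uniformly for nearby pairs of unit vectors. The lemma follows by compactness.
\end{proof}

\section{The random walk on the rotation group}\label{sec:rot}

Fix a simple ideal $\mathfrak{s}$ of the Lie algebra of $K$, with an invariant inner product. Let $\pi$ be the adjoint representation of $K$ on $\mathfrak{s}$, and put
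\[
\alpha(V):=\|\pi(V)-I\|.
\]
Then $\alpha(V^{-1}V')$ is a bi-invariant pseudometric on $K$. For an isometry $Z$ we write $\alpha(Z)=\alpha(U_Z)$, so that $\alpha(Z)\le C\tau(Z)$. The main result of this section is the following.

\begin{prop}\label{prop:words}
There is $\kappa\ge1$, depending only on $d$, such that the following holds. Let $\sigma\ge1$, and let $\mathcal{G}\subset\cW_\sigma$ satisfy $\sum_{w\in\mathcal{G}}p_w\ge1/2$. Then there is $\cX\subset\mathcal{G}$ with $|\cX|\ge2^{c\sigma/\eta}$ such that, for distinct $w,w'\in\cX$, the map $g=\varphi_w^{-1}\varphi_{w'}$ is an isometry with
\[
\tau(g)\le2^{-\sigma}\quad\text{and}\quad\alpha(g)\ge2^{-(\sigma/\eta)^\kappa}.
\]
\end{prop}

\subsection{Equidistribution}

We use the Solovay--Kitaev theorem in the form given by \cite[Lemma 5 and Theorem 6]{Va1}.

\begin{thm}\label{thm:SK}
Let $S\subset K$ be a finite symmetric set which contains $I$ and generates a dense subgroup. There is $C_S$ such that, for $0<\delta<1/2$, each element of $K$ is within $\delta$ of a product of at most $C_S\log^3(1/\delta)$ elements of $S$. The same $C_S$ serves for all small perturbations of $S$.
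\end{thm}

The last assertion holds because the constant in \cite{Va1} depends on $S$ only through its spectral gap in finitely many irreducible representations.

\begin{lem}\label{lem:R}
There are $n_1\ge1$ and a set $\cR\subset\Lambda^{n_1}$, consisting of the rearrangements of one word, such that for all tuples in $\cU$,
\begin{enumerate}
\item the set $S:=\{U_v^{-1}U_{v'}:v,v'\in\cR\}$ generates a dense subgroup of $K$;
\item for every $x\in\R^d$ there are $v,v'\in\cR$ with $|\varphi_v^{-1}\varphi_{v'}(x)-x|\ge c\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
For the tuple at the centre of $\cU$, let $H$ be the closed group generated by all the quotients $U_v^{-1}U_{v'}$ in which $v'$ is a rearrangement of $v$. Then $U_i^{-1}HU_i\subset H$ for each $i$. The semigroup generated by the $U_i$ is dense in the compact group $K$, so $H$ is normal. Since $U_{ik}^{-1}U_{ki}\in H$ for all letters $i,k$, the group $K/H$ is abelian. Thus $H=K$.

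Density is an open condition, so finitely many of the quotients generate a dense subgroup, and they continue to do so on $\cU$. A common prefix does not change a quotient. We may therefore assume that all the words involved are rearrangements of a single word $v_0$. Let $\cR$ be the set of rearrangements of $12\dots\ell\,v_0$. Then (1) holds.

Let $g=\varphi_v^{-1}\varphi_{v'}$, where $v,v'$ are rearrangements of $v_0$, and let $i\in\Lambda$. Both $g$ and $\varphi_i^{-1}g\varphi_i$ are among the isometries in (2). If all of these move $x$ by at most $\delta$, then $g$ moves both $x$ and $\varphi_i(x)$ by at most $\delta$. Hence $|(U_g-I)(\varphi_i(x)-x)|\le2\delta$. The rotations $U_g$ have no common nonzero fixed vector, so $|\varphi_i(x)-x|\le C\delta$. Now (2) follows from \eqref{eq:norm}.
\end{proof}

Note that all the words in $\cR$ have the same ratio and the same weight.

\begin{lem}\label{lem:poincare}
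Let $t\ge1$, and let $\Psi:K\to\C$ be $2^t$-Lipschitz with mean zero and $\|\Psi\|_2\ge2^{-t}$. Then $\max_{U\in S}\|\Psi(U\,\cdot\,)-\Psi\|_2\ge ct^{-3}\|\Psi\|_2$.
\end{lem}

\begin{proof}
The average of $\|\Psi(V\,\cdot\,)-\Psi\|_2^2$ over $V\in K$ is $2\|\Psi\|_2^2$. Take $V$ for which this value is attained or exceeded. Approximate it to within $2^{-2t-2}$ by a product of $Ct^3$ elements of $S$, and use the triangle inequality.
\end{proof}

\begin{lem}\label{lem:equi}
Let $t\ge1$. Let $v$ be a concatenation of independent random words, at least $Ct^7$ of which are uniformly distributed on $\cR$. Then $|\EE\Psi(U_v^{-1})-\int\Psi\,dV|\le2^{-t}$ for every $2^t$-Lipschitz $\Psi:K\to\C$ with $|\Psi|\le1$.
\end{lem}

\begin{proof}
Subtract the mean from $\Psi$. Each of the independent words $v'$ gives an operator $\Psi\mapsto\EE\Psi(U_{v'}^{-1}\,\cdot\,)$. We must estimate, at $I$, the image of $\Psi$ under the product of these operators. They preserve the mean, and increase neither the $L^2$ norm nor the Lipschitz constant.

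Let $C'$ be a large constant. As long as the $L^2$ norm exceeds $2^{-C't}$, each word which is uniform on $\cR$ multiplies it by at most $1-c(C't)^{-6}$. This follows from Lemma \ref{lem:poincare} and the parallelogram law. So the final $L^2$ norm is at most $2^{-C't}$. A $2^t$-Lipschitz function with such a small $L^2$ norm is bounded by $2^{-t}$.
\end{proof}

\begin{lem}\label{lem:comm}
There is $n_2\le C$ with the following property. If $Z,g$ are isometries with $\alpha(Z),\alpha(g)\le c$, then for some $y\in\Lambda^{n_2}$,
\[
\alpha\big(Z^{-1}g^yZ(g^y)^{-1}\big)\ge c\,\alpha(Z)\alpha(g).
\]
\end{lem}

\begin{proof}
Write $\pi(U_g)=e^X$ and $\pi(U_Z)=e^Y$, where $X,Y$ are small elements of the simple Lie algebra of $\pi(K)$. For $V\in K$ put $X_V=\pi(V)^{-1}X\pi(V)$. With $V=U_y$, the left hand side equals
\[
\|e^{X_V}e^Y-e^Ye^{X_V}\|\ge\|[X_V,Y]\|-C\|X\|\|Y\|(\|X\|+\|Y\|).
\]
If $X\neq0$ then the elements $X_V$ span the Lie algebra, whose centre is trivial. By compactness, $\max_V\|[X_V,Y]\|\ge c\|X\|\|Y\|$. Finally, by Lemma \ref{lem:equi} the set $\{U_y:y\in\Lambda^{n_2}\}$ is as dense as we wish when $n_2$ is a large multiple of $n_1$.
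\end{proof}

\subsection{A weak Diophantine property}

We need the following two results.

\begin{thm}[Breuillard, {\cite[Theorem 1.1]{Bre1}}, based on \cite{Bre2}]\label{thm:tits}
For every $D$ there is $N(D)$ such that the following holds. If a finite symmetric subset of $GL_D(\C)$ contains $I$ and generates a group which is not virtually solvable, then some two products of at most $N(D)$ of its elements freely generate a free group.
\end{thm}

\begin{thm}[{Arithmetic Nullstellensatz, \cite[Theorem 1]{KPS}}]\label{thm:null}
For every $k$ there is $C_k$ such that the following holds for $n\ge2$. Suppose that at most $n$ polynomials $P_i\in\mathbb{Z}[x_1,\dots,x_k]$, with degrees at most $n$ and coefficients bounded by $2^n$, have no common zero in $\C^k$. Then $\sum_iR_iP_i$ is a nonzero integer for some integer polynomials $R_i$, with degrees at most $n^{C_k}$ and coefficients bounded by $2^{n^{C_k}}$.
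\end{thm}

For a single tuple, the next lemma is the weak Diophantine condition of \cite{Bre1}.

\begin{lem}\label{lem:dioph}
There is $\kappa_0$, depending only on $d$, with the following property. For every tuple in $\cU$ and every $n\ge C$ there are products $V_1,V_2$ of at most $C$ elements of $S$, such that $\alpha(W(V_1,V_2))\ge2^{-n^{\kappa_0}}$ for all nontrivial reduced words $W$ of length at most $n$.
\end{lem}

\begin{proof}
Let $D=\dim\mathfrak{s}$. A virtually solvable subgroup of $GL_D(\C)$ has a normal subgroup whose index and derived length are bounded in terms of $D$ (see \cite[Chapters 3 and 10]{We}). Hence some nontrivial word $W_0$ in two letters is a law in all such groups.

The group generated by $\pi(S)$ is dense in $\pi(K)$, so it is not virtually solvable. Fix two products $X,Y$ of elements of $\pi(S)$ which are free for the tuple at the centre of $\cU$. Then some entry $P$ of $W_0(X,Y)-I$ satisfies $|P|\ge c$ throughout $\cU$.

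Fix a tuple in $\cU$. Suppose that for each pair $X_1,X_2$ of products of at most $N(D)$ of the matrices $X^{\pm1},Y^{\pm1}$, there is a nontrivial reduced word $W$ of length at most $n$ with $\|W(X_1,X_2)-I\|<\delta$. Regard the entries of $X,X^{-1},Y,Y^{-1}$ as independent variables, and add one more variable $z$. Consider the polynomial $1-zP$, together with the entries of $XX^{-1}-I$, of $YY^{-1}-I$ and of the chosen matrices $W(X_1,X_2)-I$.

At a common complex zero of these polynomials, $X$ and $Y$ would generate a group which is not virtually solvable and has no short free pair. This is impossible by Theorem \ref{thm:tits}. So Theorem \ref{thm:null} applies, with $Cn$ in place of $n$. Evaluate the resulting identity at the actual matrices and at $z=1/P$. All the variables are then bounded by $C$, and we get $1\le\delta2^{n^{\kappa_0}-1}$ for a suitable $\kappa_0=\kappa_0(d)$ and $n\ge C$. This fails for $\delta=2^{-n^{\kappa_0}}$, which proves the lemma.
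\end{proof}

\begin{lem}\label{lem:nonconc}
Let $\kappa=\kappa_0+1$. For $n\ge C$ and $V\in K$, the words $w\in\Lambda^n$ with $\alpha(V^{-1}U_w)\le2^{-n^\kappa}$ have total weight at most $2^{-cn}$.
\end{lem}

\begin{proof}
Put $\delta=2^{-n^\kappa}$ and $O=\{V\in K:\alpha(V)\le2\delta\}$. Choose $k\le Cn$ with $(3/4)^k\ell^n\le(0.9)^{2k}$. By Lemma \ref{lem:dioph} there are short products $V_1,V_2$ of elements of $S$, such that distinct reduced words of length at most $2k$ in them are more than $4\delta$ apart in our pseudometric. Let $T$ be the average of the left translations by $V_1^{\pm1},V_2^{\pm1}$.

Let $\Psi\ge0$ be supported on $\ell^n$ translates of $O$. For a given $V\in K$, at most $\ell^n$ of these reduced words move $V$ into the support of $\Psi$. By Kesten \cite{Kes}, after $2k$ steps the simple random walk on the free group gives mass at most $(3/4)^k$ to each element. Hence, by Schur's test,
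\[
\jp{T^{2k}\Psi,\Psi}\le(3/4)^k\ell^n\|\Psi\|_2^2\le(0.9)^{2k}\|\Psi\|_2^2 .
\]
As $T$ is self-adjoint, Jensen's inequality gives $\|T\Psi\|_2\le0.9\|\Psi\|_2$. So some element of $S$ moves $\Psi$ by at least $c\|\Psi\|_2$. By the parallelogram law,
\[
\Big\|\sum_{v\in\Lambda^{n_1}}p_v\Psi(U_v^{-1}\,\cdot\,)\Big\|_2\le(1-c)\|\Psi\|_2 .
\]

Starting from $1_O$ and iterating, we see that $\sum_{w\in\Lambda^n}p_w1_O(U_w^{-1}\,\cdot\,)$ has $L^2$ norm at most $2^{-cn}\|1_O\|_2$. On the set $\{V':\alpha(V^{-1}V')\le\delta\}$ this function is at least the weight in question. That set has measure comparable to the measure of $O$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:words}]
Let $n=\lfloor\sigma/\eta\rfloor$, which is large. Every word in $\cW_\sigma$ has the form $w'w''$ with $|w'|=n$. The number $s_{w'}$ takes at most $(n+1)^\ell$ values, and given its value the words $w'$ and $w''$ are independent. By Lemma \ref{lem:nonconc} and bi-invariance, for each $V\in K$ the words $w\in\cW_\sigma$ with $\alpha(V^{-1}U_w)\le2^{-n^\kappa}$ have weight at most $n^C2^{-cn}$.

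A letter $i$ with $s_i=\eta$ occurs at most $n+1$ times in a word of $\cW_\sigma$. So the words longer than $n^2$ have weight at most $1/4$, and we discard them. Sort the remaining words of $\mathcal{G}$ according to the exact value of $r_w$, the value of $U_w$ up to $c2^{-\sigma}$, and the value of $\varphi_w(0)$ up to $c2^{-2\sigma}$. For $w,w'$ in the same class, $\varphi_w^{-1}\varphi_{w'}$ is an isometry of size at most $2^{-\sigma}$.

There are at most $(2^\sigma n)^C$ classes. In the heaviest one, take a maximal subset $\cX$ whose rotations are $2^{-n^\kappa}$-separated in the pseudometric. Then $|\cX|\ge2^{cn}(2^\sigma n)^{-C}$. This is at least $2^{cn/2}$, because $\sigma\le\eta(n+1)$ and $\eta$ is small.
\end{proof}

\section{The first scales}\label{sec:first}

Let $\omega$ be the probability density on $\R^d$ proportional to $\jp{x}^{-4dq}$. For a function $\psi$ and $u\ge0$ write $\psi_u(x)=2^{du}\psi(2^ux)$. With $\psi=(\ln2)\operatorname{div}(x\omega)$, set
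\[
\mu_u:=\mu*\omega_u,\qquad f_u:=\partial_u\mu_u=\mu*\psi_u,\qquad F_m:=\Big(\int_m^{m+1}|f_u|^q\,du\Big)^{1/q}.
\]
We measure functions in the norm
\[
\|F\|_*:=\sup_x\ \omega(x)^{-1}\|F\|_{L^q(B(x,1))},
\]
which controls the $L^1$, $L^2$ and $L^q$ norms. Put $b(m):=\|F_m\|_*$ and $m_0:=8(d+1)\log\eta^{-1}$. Our aim is to prove, for every $M$, the statement
\begin{equation}\tag{$\mathrm{H}_M$}
b(m)\le m^{-Q}\quad\text{for all real }m\in[m_0,M].
\end{equation}
Set $t_0:=\eta^{-1/40}$, $m_1:=t_0/(2d)$ and $M_*:=2^{m_1/(8Q)}$. In this section we establish the base of the induction.

\begin{prop}\label{prop:base}
The statement $(\mathrm{H}_{M_*})$ holds.
\end{prop}

\subsection{Basic estimates}

Since $\omega$ is radial, for every cut-set $\cC$ and $u\ge\max_{w\in\cC}s_w$,
\begin{equation}\label{eq:ss}
\mu_u=\sum_{w\in\cC}p_w\,\varphi_w\mu_{u-s_w}\quad\text{and}\quad f_u=\sum_{w\in\cC}p_w\,\varphi_wf_{u-s_w}.
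\end{equation}
The functions $|\nabla\omega|$, $|\psi|$ and $|\nabla\psi|$ are at most $C\omega$. Hence
\begin{equation}\label{eq:der}
|f_u|\le C\mu_u\quad\text{and}\quad|\nabla\mu_u|+|\nabla f_u|\le C2^u\mu_u .
\end{equation}
We also have $\mu_u(x)\le C2^{du}\big(\mu\{|y|\ge|x|/2\}+\omega(2^{u-1}x)\big)$. Using \eqref{eq:moments} with a large fixed $k$, this gives
\begin{equation}\label{eq:tail}
\mu_u\le C2^{du}\omega,\qquad\text{and}\qquad\mu_u(x)\le C2^{-u}\omega(x)\ \text{ if }\jp{x}^{4dq}\ge2^{u/2}.
\end{equation}
Summing the $F_m$ and using \eqref{eq:tail} for $u\le m_0$, we find that $(\mathrm{H}_M)$ implies
\begin{equation}\label{eq:flat}
\begin{aligned}
\|\mu_{u'}-\mu_u\|_*&\le u^{2-Q}&&\text{for }m_0\le u\le u'\le M,\\
\|\mu_u\|_*&\le\eta^{-C}&&\text{for }0\le u\le M.
\end{aligned}
\end{equation}

The next lemma says that, at coarse scales, $F_m$ is dominated by a multiple of $\mu$.

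\begin{lem}\label{lem:dom}
Let $\sigma\ge0$ and $m\ge\sigma+1$, and let $b_0$ be the supremum of $b$ on $[m-\sigma-1,m-\sigma]$. For $H:\R^d\to[0,\infty)$ put $H^\sharp(x)=\sup_{B(x,2^{-\sigma})}H$. Then
\[
\int F_m^qH\le Cb_0^q\int\mu_\sigma^qH^\sharp .
\]
In particular $b(m)\le Cb_0\|\mu_\sigma\|_*$.
\end{lem}

\begin{proof}
By \eqref{eq:ss} and Minkowski's inequality, $F_m\le\sum_{w\in\cW_\sigma}p_w\,\varphi_wF_{m-s_w}$. For $w\in\cW_\sigma$, the ball $\varphi_w^{-1}B(x,2^{-\sigma-1})$ has radius between $1/2$ and $1$. So the $L^q$ mean of $\varphi_wF_{m-s_w}$ over $B(x,2^{-\sigma-1})$ is at most
\[
Cb_0\,r_w^{-d}\omega(\varphi_w^{-1}x)\le Cb_0\,\big((\varphi_w\mu)*\omega_\sigma\big)(x).
\]
Here we used $\mu(B(0,C))\ge1/2$. Summing over $w$, the $L^q$ mean of $F_m$ over this ball is at most $Cb_0\mu_\sigma(x)$. Raise this to the power $q$, multiply by $H^\sharp(x)$ and integrate. For the last claim, let $H$ be the indicator of a unit ball.
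\end{proof}

\subsection{A Fourier estimate}

Let $\beta(\xi)$ be the $L^2(K)$ norm of $V\mapsto\widehat\mu(V\xi)$.

\begin{lem}\label{lem:fourier}
We have $\beta(\xi)\le2^{1-t_0}$ whenever $|\xi|\ge1/\eta$.
\end{lem}

\begin{proof}
Put $R_0=\eta^{-0.6}$ and $\delta=\eta^{0.4}$. Let $R_0\le|\xi|\le8R_0$, and suppose that $\beta(\xi)\ge2^{-t_0}$. We claim that for some $g=\varphi_v^{-1}\varphi_{v'}$ with $v,v'\in\cR$,
\begin{equation}\label{eq:move}
\|\widehat{g\mu}(V\xi)-\widehat\mu(V\xi)\|_{L^2(dV)}\ge c\delta\beta(\xi).
\end{equation}
Let $\Psi(V)=\widehat\mu(V\xi)/\beta(\xi)$, which is $2^{2t_0}$-Lipschitz. After division by $\beta(\xi)$, the function in \eqref{eq:move} is
\[
\Psi_g(V)=e^{i\jp{V\xi,g(0)}}\Psi(U_g^{-1}V)-\Psi(V).
\]
We may assume that $\|\Psi_g\|_2\le\delta$ for all these $g$. Since $|\xi||g(0)|\le C\delta$, each element of $S$ then moves $\Psi$ by at most $C\delta$. By Lemma \ref{lem:poincare} we can write $\Psi=z+\Psi_0$, where $z$ is a constant and $\|\Psi_0\|_2\le Ct_0^3\delta\le\eta^{0.3}$. In particular $|z|\ge1/2$. Up to an error $O(\delta\eta^{0.3})$ in $L^2$,
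\[
\Psi_g(V)=iz\jp{V\xi,g(0)}+\Psi_0(U_g^{-1}V)-\Psi_0(V).
\]
Project orthogonally onto the space of functions $V\mapsto\jp{V\xi,x}$, where $x\in\C^d$ and the pairing is bilinear. This projection commutes with left translations. If it sends $\Psi_0$ to $iz\jp{V\xi,x}$, then it sends the last expression to $iz\jp{V\xi,g(0)+U_gx-x}$. By \eqref{eq:schur} the norm of this function is at least $c|\xi||g(\operatorname{Re}x)-\operatorname{Re}x|$. Lemma \ref{lem:R}(2) now gives \eqref{eq:move}.

Let $\overline\beta(R)=\sup_{|\xi|\ge R}\beta(\xi)$. Since $\beta(\xi)\le\sum_{w\in\cC}p_w\beta(r_w\xi)$ for every cut-set $\cC$, the supremum may be restricted to $R\le|\xi|\le2R$. Suppose that $R_0\le R\le2R_0$ and $\overline\beta(R)\ge2^{1-t_0}$. Let $2^{n_1\eta}R\le|\xi|\le2^{n_1\eta+1}R$, and write
\[
\widehat\mu(V\xi)=\sum_{v\in\Lambda^{n_1}}p_v\,\widehat{\varphi_v\mu}(V\xi).
\]
The function $\widehat{\varphi_v\mu}(V\xi)$ has norm $\beta(r_v\xi)\le\overline\beta(R)$. For $v\in\cR$ these norms are equal. Either they are less than $\overline\beta(R)/2$, or \eqref{eq:move} applies at $r_v\xi$ and two of these functions are at distance at least $c\delta\beta(r_v\xi)$. In both cases we obtain
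\[
\overline\beta(2^{n_1\eta}R)\le(1-c\delta^2)\overline\beta(R).
\]
If $\overline\beta(2R_0)>2^{1-t_0}$, we can iterate this $\lfloor1/(n_1\eta)\rfloor$ times, starting from $R_0$. This gives $\overline\beta(2R_0)\le2^{-c\eta^{-0.2}}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:base}]
The function $\widehat\psi$ is radial and integrable, and $|\widehat\psi(\xi)|\le C|\xi|$. By Fourier inversion and Lemma \ref{lem:fourier}, for $0\le u\le m_1+2$,
\[
\|f_u\|_\infty\le C\eta^{-d-1}2^{-u}+C2^{du-t_0}\le C\eta^{-d-1}2^{-u}.
\]
We use this bound where $\jp{x}^{4dq}<2^{u/2}$, and \eqref{eq:der} and \eqref{eq:tail} elsewhere. This gives $|f_u|\le C\eta^{-d-1}2^{-u/2}\omega$. Hence
\[
b(m)\le2^{-m/4}\le m^{-Q}\quad\text{for }m_0\le m\le m_1+1 .
\]
Now suppose that $(\mathrm{H}_M)$ holds, where $m_1+1\le M\le M_*$, and let $M\le m\le M+1$. By Lemma \ref{lem:dom} with $\sigma=m-m_1-1$, and by \eqref{eq:flat},
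\[
b(m)\le\eta^{-C}2^{-m_1/4}\le(M_*+1)^{-Q}.
\]
Thus $(\mathrm{H}_{M+1})$ holds, and the proposition follows.
\end{proof}

\section{An almost monotone energy}\label{sec:energy}

From now on we fix $M\ge M_*$ and assume $(\mathrm{H}_M)$. Note that $M$ is as large as we please, and that $1/\eta\le(\log M)^{41}$. With $\kappa$ as in Proposition \ref{prop:words}, set
\[
\theta:=\frac1{10\kappa},\qquad t:=\lceil(\log M)^2\rceil,\qquad j:=M^\theta,\qquad N:=j^2,\qquad\epsilon:=M^{-4}.
\]
Thus $2^{-ct}$ is smaller than any fixed power of $1/M$. As $\theta$ depends only on $d$, we may assume that $Q\ge2+4/\theta$. Then \eqref{eq:flat} gives
\begin{equation}\label{eq:eps}
\|\mu_u-\mu_j\|_*\le\epsilon\quad\text{for }j\le u\le M.
\end{equation}
We define the weight and the energy by
\[
\rho:=\mu_j+\epsilon\omega,\qquad e(u):=\int|f_u|^q\rho^{1-q},\qquad E(m):=\int_m^{m+1}e(u)\,du=\int F_m^q\rho^{1-q}.
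\]
Let $\oE(x)$ and $\ob(x)$ be the suprema of $E$ and $b$ over $[x,M]$. The function $\oE$ is continuous and nonincreasing. For $x\ge m_0$ we have $\oE(x)\le C\epsilon^{1-q}\ob(x)^q\le M^{4q}$.

\subsection{Comparison of the two norms}

\begin{lem}\label{lem:compare}
For $2N\le x\le M$ we have $\ob(x)^q\le M\oE(x-N)+2^{-t}$.
\end{lem}

\begin{proof}
Let $Y$ be the set of $y\in\R^d$ such that $\mu_j(y)>3\mu_{m_0}(y)$ or $\jp{y}^{4dq}\ge2^{m_0}$. Outside $Y$ we have $\omega\ge\eta^C$ and $\rho\le\eta^{-C}$, by \eqref{eq:tail}. Hence
\[
\|F_m1_{\R^d\setminus Y}\|_*\le\eta^{-C}E(m)^{1/q}.
\]
By \eqref{eq:der} and \eqref{eq:tail}, at each point within $2^{-2j}$ of $Y$ we have either $\mu_j>2\mu_{m_0}$ or $\mu_{m_0}\le C2^{-m_0}\omega$. So at such points
\[
\mu_{2j}\le|\mu_{2j}-\mu_{m_0}|+|\mu_j-\mu_{m_0}|+C2^{-m_0}\omega .
\]
By \eqref{eq:flat}, the $\|\cdot\|_*$ norm of the right hand side tends to $0$ with $\eta$. Lemma \ref{lem:dom} with $\sigma=2j$ therefore gives $\|F_m1_Y\|_*\le\frac12\ob(m-3j)$ for $m_0+3j\le m\le M$. Consequently,
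\[
\ob(x)\le\eta^{-C}\oE(x)^{1/q}+\tfrac12\ob(x-3j)\quad\text{for }m_0+3j\le x\le M.
\]
Iterate this $t$ times, using $3jt\le N$ and $\ob(m_0)\le1$.
\end{proof}

The induction step will follow easily from Lemma \ref{lem:compare} once we know that $\oE(M/2)<M^{-2qQ}$. So in the rest of this section and in the next one we assume, aiming for a contradiction, that
\begin{equation}\label{eq:contra}
\oE(M/2)\ge M^{-2qQ}.
\end{equation}

\subsection{Dissipation}

Let $\cC$ be a cut-set with $\sigma\le s_w\le\sigma+j$ for all $w\in\cC$, where $\sigma\ge0$. Put $\rho_\cC:=\sum_{w\in\cC}p_w\,\varphi_w\rho$, and for $w\in\cC$ let
\[
\Delta(w,u):=\int\Big|\frac{f_u}{\rho}-\frac{f_{u+s_w}}{\rho_\cC}\circ\varphi_w\Big|^q\rho .
\]

\begin{prop}\label{prop:diss}
If $N\le T\le M/2$ and $T+\sigma+2N\le m\le M$, then
\[
c\sum_{w\in\cC}p_w\int_m^{m+1}\Delta(w,u-s_w)\,du\le\sum_{w\in\cC}p_wE(m-s_w)-E(m)+M^{-2}\oE(T).
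\]
\end{prop}

\begin{proof}
Since $q\ge2$, every real random variable $X$ satisfies $c\,\EE|X-\EE X|^q\le\EE|X|^q-|\EE X|^q$. Given $x\in\R^d$, let $X$ take the value $\varphi_wf_{u-s_w}(x)/\varphi_w\rho(x)$ with probability $p_w\,\varphi_w\rho(x)/\rho_\cC(x)$. By \eqref{eq:ss} its mean is $f_u(x)/\rho_\cC(x)$. Multiplying the inequality by $\rho_\cC(x)$ and integrating, we get
\[
c\sum_wp_w\Delta(w,u-s_w)\le\sum_wp_w\,e(u-s_w)-\int|f_u|^q\rho_\cC^{1-q}.
\]
Integrate this over $u\in[m,m+1]$. It remains to show that
\[
\int F_m^qH\le M^{-2}\oE(T),\quad\text{where }H=\max\{\rho^{1-q}-\rho_\cC^{1-q},0\}.
\]

We first check that $\rho$ is almost stationary. By \eqref{eq:ss} we have $\mu_{\sigma+2j}=\sum_wp_w\,\varphi_w\mu_{\sigma+2j-s_w}$, and all the indices here lie in $[j,M]$. So \eqref{eq:eps} gives $\|\rho_\cC-\rho\|_1\le C\epsilon$.

We apply Lemma \ref{lem:dom} with $\sigma'=\sigma+3j$ in place of $\sigma$. By \eqref{eq:der} we have $|\nabla\rho|\le C2^j\rho$, and hence $|\nabla\rho_\cC|\le C2^{\sigma+2j}\rho_\cC$. It follows that $H^\sharp\le H+C2^{-j}\rho^{1-q}$. Moreover,
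\[
H\le\rho^{1-q},\qquad H\le q\rho^{-q}|\rho_\cC-\rho|,\qquad\mu_{\sigma'}\le\rho+|\mu_{\sigma'}-\mu_j|.
\]
Using \eqref{eq:eps} again,
\[
\int\mu_{\sigma'}^qH^\sharp\le C\|\rho_\cC-\rho\|_1+C2^{-j}+C\int|\mu_{\sigma'}-\mu_j|^q(\epsilon\omega)^{1-q}\le C\epsilon .
\]
Thus $\int F_m^qH\le C\epsilon\,\ob(T+N)^q$. By Lemma \ref{lem:compare} and \eqref{eq:contra}, this is at most $M^{-2}\oE(T)$.
\end{proof}

\begin{cor}\label{cor:budget}
If $\sigma\le M/4$ and $N\le T\le M/2-3N$, then
\[
\sum_{w\in\cC}p_w\int_{T+3N}^{M/2}\Delta(w,u)\,du\le C(\sigma+j)\oE(T).
\]
\end{cor}

\begin{proof}
Let $x=T+3N+\sigma$, and let $n$ be the least integer with $x+n\ge M/2+\sigma+j$. Sum Proposition \ref{prop:diss} over $m=x,\dots,x+n-1$. The sum of the left hand sides dominates $c$ times the expression in the corollary. The sum of the right hand sides is at most
\[
\sum_wp_w\int_{x-s_w}^xe(u)\,du+\oE(T)\le(\sigma+j+2)\oE(T).\qedhere
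\]
\end{proof}

We call an interval $[T,T']\subset[N,M/2]$ a \emph{plateau} if $\oE(T')\ge\oE(T)/2$.

\begin{cor}\label{cor:plateau}
If $[T,T']$ is a plateau and $J\subset[T+3N,T']$ is an interval of length $t$, then $\int_Je(u)\,du\ge ct\oE(T)$.
\end{cor}

\begin{proof}
Choose $m\in[T',M]$ with $E(m)=\oE(T')$. For $x\in J$, apply Proposition \ref{prop:diss} to $\cC=\cW_{m-x}$. Since $m-s_w\in[x-1,x]$ for $w\in\cC$, we get
\[
\int_{x-1}^{x+1}e(u)\,du\ge E(m)-M^{-2}\oE(T)\ge\oE(T)/3 .
\]
Now sum over disjoint subintervals of $J$ of length $2$.
\end{proof}

\section{Approximate symmetries}\label{sec:sym}

Put $h_u:=f_u\rho^{(1-q)/q}$, so that $\|h_u\|_q^q=e(u)$. Let $n_3:=n_1\lceil(\log M)^{50}\rceil$. In this section $v$ is a random word of length $2n_3$, whose letters are independent with law $p$. For an isometry $Z$ and $u\ge N$, define
\[
D_u(Z):=\big(\EE\,\|h_{u-s_v}\circ Z^v-h_{u-s_v}\|_q^q\big)^{1/q}.
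\]
Isometries preserve the $L^q$ norm, and so
\begin{equation}\label{eq:length}
D_u(ZZ')\le D_u(Z)+D_u(Z')\quad\text{and}\quad D_u(Z^{-1})=D_u(Z).
\end{equation}

\subsection{An upper bound}

Overlaps between typical words are approximate symmetries at most scales.

\begin{prop}\label{prop:upper}
Let $N\le\sigma\le M/4$. There are functions $\Gamma_w:[N,M/2]\to[0,\infty)$, for $w\in\cW_\sigma$, such that
\begin{enumerate}
\item $\sum_wp_w\int_{T+4N}^{M/2}\Gamma_w(u)\,du\le C\sigma\oE(T)$ for $N\le T\le M/2-4N$;
\item if $w,w'\in\cW_\sigma$ and $g=\varphi_w^{-1}\varphi_{w'}$ is an isometry with $\tau(g)\le2^{-\sigma}$, then $D_u(g^y)^q\le\Gamma_w(u)+\Gamma_{w'}(u)$ for all $y\in\Lambda^{n_2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cC$ consist of the words $wyv$ with $w\in\cW_\sigma$, $|y|=n_2$ and $|v|=2n_3$. This is a cut-set with $\sigma\le s_{wyv}\le\sigma+j$. With $\Delta$ defined by $\cC$, set
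\[
\Gamma_w(u):=C\sum_{y\in\Lambda^{n_2}}\EE\big[\Delta(wyv,u-s_v)+2^{-j}e(u-s_v)\big].
\]
Since $p_y\ge c$ and $s_v\le N$, part (1) follows from Corollary \ref{cor:budget}.

For (2), let $Z=g^{yv}$, so that $\varphi_{w'yv}=\varphi_{wyv}Z$. By \eqref{eq:conj} we have $\tau(Z)\le2^{j-N}$. From \eqref{eq:moments} we get
\[
\jp{x}|\nabla\rho(x)|\le C2^{(d+1)j}\omega(x)\le2^{(d+2)j}\rho(x).
\]
As $N=j^2$, it follows that $|\rho\circ Z^{\pm1}/\rho-1|\le2^{-j}$.

Put $u'=u-s_v$ and $s=s_{wyv}=s_{w'yv}$. Let $G=f_{u'}/\rho$ and $G'=(f_{u'+s}/\rho_\cC)\circ\varphi_{wyv}$. In the norm of $L^q(\rho)$,
\begin{align*}
\|G\circ Z-G\|&\le\|(G-G')\circ Z\|+\|G'\circ Z-G\|\\
&\le2\Delta(wyv,u')^{1/q}+\Delta(w'yv,u')^{1/q}.
\end{align*}
Since $h_{u'}=G\rho^{1/q}$, the norm $\|h_{u'}\circ Z-h_{u'}\|_q$ exceeds the left hand side by at most $C2^{-j}e(u')^{1/q}$. Taking $q$th powers and expectations gives (2).
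\end{proof}

\subsection{A lower bound}

An isometry whose size is somewhat larger than $2^{-u}$ is not an approximate symmetry.

\begin{prop}\label{prop:lower}
Let $[T,T']$ be a plateau, and let $J\subset[T+4N,T']$ be an interval of length $t$. Let $Z$ be an isometry with $2^{t-u}\le\tau(Z)\le2^{3t-u}$ for all $u\in J$. Then
\[
\int_JD_u(Z)^q\,du\ge ct\oE(T).
\]
\end{prop}

We first check that $h_u$ lives at frequencies near $2^u$. Fix a Schwartz function $\chi$ such that $\widehat\chi=1$ on $B(0,1)$ and $\widehat\chi=0$ outside $B(0,2)$.

\begin{lem}\label{lem:freq}
For $N/2\le u\le M$,
\[
\|\jp{x}\nabla h_u\|_q\le M^C2^u\quad\text{and}\quad\|h_u-h_u*(\chi_{u+t/5}-\chi_{u-t/5})\|_q\le M^C2^{-t/5}.
\]
\end{lem}

\begin{proof}
Let $W=\rho^{(1-q)/q}$. Then $W\le M^4\omega^{(1-q)/q}$ and $|\nabla W|\le C2^jW$. By \eqref{eq:flat},
\[
\|\jp{x}\mu_u\,\omega^{(1-q)/q}\|_q^q\le C\|\mu_u\|_*^q\int\jp{x}^q\omega\le M .
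\]
Together with \eqref{eq:der} this gives the first bound. It follows that $\|h_u-h_u*\chi_{u+t/5}\|_q\le M^C2^{-t/5}$.

Next let $\omega'=\jp{x}\omega$, and note that $\omega'\le C\omega*\omega'$. By the definition of $\psi$, we have $f_u=\operatorname{div}G$ for a vector field $G$ with $|G|\le C2^{-u}\mu_u*\omega'_u$. The function $\omega'\omega^{(1-q)/q}$ is a multiple of $\jp{x}^{1-4d}$, and so it is integrable. Hence convolution with $\omega'_u$ has norm at most $C$ on $L^q(\omega^{1-q})$, which gives $\|GW\|_q\le M^C2^{-u}$. From $h_u=\operatorname{div}(GW)-\jp{G,\nabla W}$ we now get
\[
\|h_u*\chi_{u-t/5}\|_q\le C(2^{u-t/5}+2^j)\|GW\|_q\le M^C2^{-t/5}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Write $v=v_1v_2$ with $|v_1|=|v_2|=n_3$, and cut $v_2$ into blocks of length $n_1$. Put $\tau=\tau(Z)$, $x_0=\varphi_{v_1}(0)$ and $z=Z(x_0)-x_0$. Then $|x_0|\le n_3$ and $|z|\le2^{t/4}\tau$. Let $\Omega$ be the event that
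\begin{enumerate}
\item $s_{v_1}\ge10t$;
\item at least $t^8$ of the blocks of $v_2$ lie in $\cR$;
\item $|z|\ge2^{-t/4}\tau$.
\end{enumerate}

We claim that $\Omega$ has probability at least $1/2$. Conditions (1) and (2) hold with probability close to $1$, by the law of large numbers and because $\eta n_3\ge(\log M)^9$. If $\|U_Z-I\|\le\tau/(4n_3)$ then (3) always holds. Otherwise (3) can fail only when $x_0$ lies in a fixed slab of width $8n_32^{-t/4}$.

Now $\mu$ is the law of $\varphi_{v_1}(X)$, where $X$ has law $\mu$ and is independent of $v_1$. Also $|X|\le C$ with probability at least $1/2$. So the probability that (1) holds and (3) fails is at most $2\mu(Y)$, where $Y$ is the intersection of $B(0,2n_3)$ with a slab of width $2^{-t/5}$. Let $Y'$ be the $2^{-t}$-neighbourhood of $Y$. Then
\[
\mu(Y)\le C\int_{Y'}\mu_t\le C(n_3^d2^{-t/5})^{1/2}\|\mu_t\|_2 ,
\]
which is small by \eqref{eq:flat}. This proves the claim.

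Condition on $v_1$, on the positions of the blocks of $v_2$ which lie in $\cR$, and on all the other blocks. These data determine $s_v$ and whether $\Omega$ occurs, and we suppose that it does. The remaining blocks are independent and uniform on $\cR$. Denote the conditional expectation by $\EE'$. Fix $u\in J$, and put $u'=u-s_v$ and $h=h_{u'}$.

We first replace $Z^v$ by the translation by $\zeta:=r_v^{-1}U_v^{-1}z$. Note that $|\zeta|\le1$. The isometry $Z'(x):=Z^v(x)-\zeta$ satisfies
\[
Z'(x)-x=r_v^{-1}U_v^{-1}(U_Z-I)\,r_{v_1}U_{v_1}\varphi_{v_2}(x).
\]
So (1) gives $\tau(Z')\le2^{-u'-6t}$. Joining $Z'$ to the identity by a path of isometries and using Lemma \ref{lem:freq}, we obtain
\begin{equation}\label{eq:transl}
\|h\circ Z^v-h(\,\cdot+\zeta)\|_q\le C\tau(Z')\|\jp{x}\nabla h\|_q\le M^C2^{-6t}.
\end{equation}

Let $\chi'=\chi_{u'+t/5}-\chi_{u'-t/5}$. For $\xi$ in the support of $\widehat{\chi'}$ we have $2^{t/2}\le|\xi||\zeta|\le2^{4t}$, by (3) and the assumption on $\tau$. Moreover $\zeta$ is the image of a fixed vector under $U_{v_2}^{-1}$. By (2), Lemma \ref{lem:equi} and Lemma \ref{lem:osc}, the quantity $|\EE'e^{i\jp{\xi,\zeta}}|$ is as small as we wish, uniformly for these $\xi$.

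Thus the operator $F\mapsto\EE'(F*\chi')(\,\cdot+\zeta)$ has arbitrarily small norm on $L^2$. Its norm on $L^\infty$ is at most $C$, so by interpolation its norm on $L^q$ is at most $1/2$. Together with Lemma \ref{lem:freq}, this gives
\[
\EE'\|h(\,\cdot+\zeta)-h\|_q\ge\|h\|_q-\|\EE'h(\,\cdot+\zeta)\|_q\ge\tfrac12\|h\|_q-M^C2^{-t/5}.
\]
By \eqref{eq:transl} and Jensen's inequality, it follows that
\[
D_u(Z)^q\ge c\,\EE[1_\Omega\,e(u-s_v)]-2^{-t/10}.
\]
The event $\Omega$ does not depend on $u$. We integrate over $J$, apply Corollary \ref{cor:plateau} to $J-s_v$, and absorb the last term by \eqref{eq:contra}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We keep the notation of the last two sections. In particular $M\ge M_*$ and $(\mathrm{H}_M)$ holds.

\begin{prop}\label{prop:step}
We have $\oE(M/2)<M^{-2qQ}$.
\end{prop}

\begin{proof}
Assume \eqref{eq:contra}, and let $P=\lfloor\theta\log M/(3q)\rfloor$. Since $\oE(N)/\oE(M/2)\le M^{4q+2qQ}$, there are an integer $L\le C$ and points
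\[
N=T_0\le T_1\le\dots\le T_{PL}=M/2
\]
such that each $[T_k,T_{k+1}]$ is a plateau. Let $I_k=[T_k+4N,T_{k+1}]$, which may be empty. For $1\le i\le P$, stage $i$ consists of the indices $k$ with $(i-1)L\le k<iL$. Let $\lambda_i$ be the sum, over these $k$, of the measures $\oE(T_k)^{-1}1_{I_k}(u)\,du$. Put
\[
|Z|_i:=\Big(\int D_u(Z)^q\,d\lambda_i(u)\Big)^{1/q}.
\]
By \eqref{eq:length}, this quantity is subadditive and invariant under inversion.

\emph{Choice of words.} For $0\le i\le P$ let $\sigma_i=2N\cdot8^{qi}$. Then $\sigma_i/\eta\le M^{5\theta}$, and so $(\sigma_i/\eta)^\kappa\le\sqrt M$. Apply Proposition \ref{prop:upper} with $\sigma=\sigma_i$. By its first part,
\[
\sum_{w\in\cW_{\sigma_i}}p_w\sum_{l=\max\{i,1\}}^{P}2^{i-l}\int\Gamma_w\,d\lambda_l\le C\sigma_i .
\]
So the words for which the inner sum is at most $2C\sigma_i$ have weight at least $1/2$. Among them, Proposition \ref{prop:words} provides a set $\cX_i$ with
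\begin{equation}\label{eq:many}
|\cX_i|\ge2^{c\sigma_i/\eta}.
\end{equation}
Let $w,w'\in\cX_i$ be distinct, let $g=\varphi_w^{-1}\varphi_{w'}$, and let $y\in\Lambda^{n_2}$. By Proposition \ref{prop:words}, \eqref{eq:conj} and the second part of Proposition \ref{prop:upper}, there is a constant $C_1\le C$ such that
\begin{equation}\label{eq:pairs}
\tau(g^y)\le2^{-N},\qquad\alpha(g)\ge2^{-\sqrt M},\qquad|g^y|_l\le C_14^{i-l}\sigma_l^{1/q}
\end{equation}
for $\max\{i,1\}\le l\le P$. In the last bound we used $(2^{l-i}\sigma_i)^{1/q}\le4^{i-l}\sigma_l^{1/q}$.

\emph{The commutators.} We shall construct isometries $Z_0,\dots,Z_P$ such that, for $i<l\le P$,
\begin{equation}\label{eq:Z}
\tau(Z_i)\le2^{-T_{iL}},\qquad\alpha(Z_i)\ge2^{-2(i+1)\sqrt M},\qquad|Z_i|_l\le4C_14^{i-l}\sigma_l^{1/q}.
\end{equation}
For $i=P$ the first two bounds contradict $\alpha\le C\tau$, because $T_{PL}=M/2$ and $P\le\log M$. So the construction will prove the proposition.

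For $Z_0$ take any $g^y$ as in \eqref{eq:pairs}, with $i=0$. Let $i\ge1$, and suppose that $Z=Z_{i-1}$ has been constructed. Fix $w_0\in\cX_i$. For $w,w'\in\cX_i$ and $y\in\Lambda^{n_2}$, set
\[
g_w=\varphi_{w_0}^{-1}\varphi_w,\qquad\Theta_y(w)=g_w^yZ(g_w^y)^{-1},\qquad\delta(w,w')=\max_y\tau\big(\Theta_y(w)^{-1}\Theta_y(w')\big).
\]
By \eqref{eq:tau}, $\delta$ is the distance induced by a map from $\cX_i$ to a normed space of dimension at most $C$. By \eqref{eq:pairs} and \eqref{eq:Z},
\begin{equation}\label{eq:Theta}
\delta(w,w')\le2^{2-T_{(i-1)L}}\quad\text{and}\quad|\Theta_y(w)|_i^q\le C\sigma_i .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\delta(w,w')\le2^{-T_{iL}-1}\quad\text{for some distinct }w,w'\in\cX_i.
\end{equation}

Granting this, let $g=\varphi_w^{-1}\varphi_{w'}$. Choose $y$ by Lemma \ref{lem:comm}, and put
\[
Z_i:=Z^{-1}g^yZ(g^y)^{-1}=(g_w^y)^{-1}\,\Theta_y(w)^{-1}\Theta_y(w')\,g_w^y .
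\]
The second expression shows that $\tau(Z_i)\le2\delta(w,w')\le2^{-T_{iL}}$. Lemma \ref{lem:comm} and \eqref{eq:pairs} give the required bound on $\alpha(Z_i)$. Finally, for $l>i$,
\[
|Z_i|_l\le2|g^y|_l+2|Z|_l\le(2C_1+2C_1)4^{i-l}\sigma_l^{1/q}.
\]
Thus \eqref{eq:Z} holds for $Z_i$.

\emph{Proof of \eqref{eq:claim}.} Suppose that it fails. Say that a pair of distinct words has level $n\in\mathbb{Z}$ if
\[
2^{-(n+1)t}<\delta(w,w')\le2^{-nt}.
\]
All the levels lie in the set $\mathcal{N}$ of integers $n$ with $T_{(i-1)L}-t-2\le nt\le T_{iL}+1$. Let $J_n=[(n+2)t,(n+3)t]$. Call $n\in\mathcal{N}$ regular if $J_n\subset I_k$ for some $k$ in stage $i$. At most $CN/t$ elements of $\mathcal{N}$ are not regular.

Suppose that the pair $w,w'$ has a regular level $n$, and that $y$ realises the maximum in $\delta(w,w')$. Then Proposition \ref{prop:lower} applies to $J_n$ and $\Theta_y(w)^{-1}\Theta_y(w')$. By \eqref{eq:length}, there is a constant $c_1\ge c$ such that the inequality
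\begin{equation}\label{eq:mark}
\sum_y\int_{J_n}D_u(\Theta_y(w))^q\,d\lambda_i(u)\ge c_1t
\end{equation}
holds for $w$ or for $w'$.

Let $\mathcal{N}(w)$ be the set of $n\in\mathcal{N}$ which either are not regular or satisfy \eqref{eq:mark}. We have shown that the level of $w,w'$ always lies in $\mathcal{N}(w)\cup\mathcal{N}(w')$. By \eqref{eq:Theta} and since $N\le\sigma_i$, we have $|\mathcal{N}(w)|\le C\sigma_i/t$. As $|\mathcal{N}|\le M\le2^t$, there are at most $2^{C\sigma_i}$ possibilities for the set $\mathcal{N}(w)$.

Consider the words for which $\mathcal{N}(w)$ equals a given set $\mathcal{N}_0$. The levels of all pairs of these words lie in $\mathcal{N}_0$. If $n=\min\mathcal{N}_0$, the words therefore form a set of diameter at most $2^{-nt}$. It splits into at most $2^{Ct}$ parts of diameter at most $2^{-(n+1)t}$, and within each part the levels lie in $\mathcal{N}_0\setminus\{n\}$. Continuing in this way, we end with single words. Hence there are at most $2^{Ct|\mathcal{N}_0|}\le2^{C\sigma_i}$ such words.

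Altogether $|\cX_i|\le2^{C\sigma_i}$, with $C$ independent of $\eta$. For small $\eta$ this contradicts \eqref{eq:many}. This proves \eqref{eq:claim}, and with it the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $r_*$ so that $\eta$ is small enough for all of the above. By Proposition \ref{prop:base}, $(\mathrm{H}_{M_*})$ holds. Suppose that $(\mathrm{H}_M)$ holds for some $M\ge M_*$. By Proposition \ref{prop:step} and Lemma \ref{lem:compare},
\[
\ob(M-2)^q\le M^{1-2qQ}+2^{-t}.
\]
Lemma \ref{lem:dom} with $\sigma=1$ now gives $b(m)\le C\ob(M-2)\le m^{-Q}$ for $M\le m\le M+1$. Thus $(\mathrm{H}_M)$ holds for all $M$.

By \eqref{eq:flat}, the functions $\mu_u$ converge in $L^q$ as $u\to\infty$. They also converge weakly to $\mu$, so $\mu$ has a density in $L^q$.

Finally, for $m\ge m_0$ we have $\int_m^{m+1}\|f_u\|_2^2\,du\le\|F_m\|_2^2\le Cm^{-2Q}$. By Plancherel's theorem,
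\[
\int|\widehat\mu(\xi)|^2\int_{m_0}^\infty u^Q|\widehat\psi(2^{-u}\xi)|^2\,du\,d\xi<\infty .
\]
The function $\widehat\psi$ is continuous, radial and not identically zero. So the inner integral is at least $c\log^Q|\xi|$ for large $\xi$, which gives the last assertion of the theorem.
\end{proof}

\end{document}
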